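\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\nin}{\mathrm{ni}}
\newcommand{\inv}{\mathrm{inv}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lord}{lord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}

\title{Log canonical models of singular foliated pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

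\begin{abstract}
We construct the log canonical model over a pair $(X,\Delta)$ with an arbitrary foliation $\F$, with respect to $(1-t)(K_X+\Delta)+t(K_\F+\Delta^{\nin})$, for every rational $0\le t<1$, when the two summands are $\Q$-Cartier. The case $t=0$ is the theorem of Odaka and Xu. The range is optimal: for $t=1$ the model need not exist.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$. A singular pair $(X,\Delta)$ has many partial resolutions with log canonical (lc) singularities. Odaka and Xu \cite{OX} showed that, when $K_X+\Delta$ is $\Q$-Cartier, exactly one of them has relatively ample log canonical divisor. Fujino and Hashizume \cite{FH} extended this to real coefficients, and Liu and Xie \cite{LX} proved the underlying minimal model theorem for generalized pairs. The recent preprints on log abundance \cite{OAI, Ab} remove the $\Q$-Cartier assumption, by \cite[Lemma 2.2]{OX}.

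The same question can be asked when $X$ carries a foliation $\F\subset T_X$. Let $\Delta^{\nin}$ be the part of $\Delta$ that is not $\F$-invariant. Following \cite{SS, C+}, we put
$$K_t(X,\Delta)=(1-t)(K_X+\Delta)+t(K_\F+\Delta^{\nin}),\qquad 0\le t\le 1,$$
and we ask for a partial resolution on which $K_t$ is lc and relatively ample. We call it the \textit{$t$-log canonical model} (see Definition \ref{d-model}). The minimal model program for $K_t$ has been developed for surfaces \cite{SS}, for algebraically integrable foliations \cite{C+}, and in corank one on threefolds \cite{Th}. In those cases one can start from a reduction of singularities; see the survey \cite{CS}. In this paper we make no assumption on the dimension, the rank or the leaves.

\begin{theorem}\label{t-main}
Let $X$ be a normal variety, $\F$ a foliation on $X$, and $\Delta$ a $\Q$-divisor with coefficients in $[0,1]$. Assume that $K_X+\Delta$ and $K_\F+\Delta^{\nin}$ are $\Q$-Cartier. Then for every rational $0\le t<1$ the $t$-log canonical model over $(X,\F,\Delta)$ exists and is unique.
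\end{theorem}

Taking either $t=0$ or $\F=T_X$ gives \cite[Theorem 1.1]{OX}. One would most like to include the endpoint $t=1$, which concerns $K_\F$ alone. This is impossible.

\begin{theorem}\label{t-sharp}
Theorem \ref{t-main} is false for $t=1$, even for algebraically integrable foliations. There is also a normal threefold with a foliation $\F$ such that $K_\F\sim 0$ and $(X,\F,0)$ has no $1$-log canonical model.
\end{theorem}

We do not know whether it suffices in Theorem \ref{t-main} that $K_t(X,\Delta)$ alone be $\Q$-Cartier. As in the classical case, ampleness has the following consequence. The ideals $\fa_m$ are defined in \eqref{e-am}.

\begin{corollary}\label{c-vol}
Under the assumptions of Theorem \ref{t-main}, the locus where $(X,\F,\Delta)$ is not $t$-lc is closed, and its preimage in the model is a divisor. If this locus is a point and $n=\dim X$, then $\lim n!\,m^{-n}\dim_\C\OO_X/\fa_m$ is a positive rational number.
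\end{corollary}

Roughly speaking, we replace the foliation by an ordinary boundary with the same log canonical algebra. The main tool is Theorem \ref{t-base}, which refines the pseudo-effectivity theorem of Campana and P\u aun \cite{CP} to a statement about base loci. We use it twice. In Section \ref{s-thr} it shows that finitely many divisors determine the algebra. That section relies on Xu's theorem \cite{Xu}, and it proves a form of McKernan's conjecture on interpolated thresholds by the induction scheme of Hacon, McKernan and Xu \cite{HMX}. In Section \ref{s-ex} it produces the boundary. There we use \cite{OX, HX} and the envelope property of normal varieties, proved in the recent preprints \cite{Wu, FHX}.

\section{Log canonical models}

\begin{Def}\label{d-model}
For a projective birational morphism $f\colon Y\to X$ with $Y$ normal, let $\Delta_Y$ be the sum of $f_*^{-1}\Delta$ and the reduced exceptional divisor. When $K_t(X,\Delta)$ is $\Q$-Cartier, write
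$$K_t(Y,\Delta_Y)=f^*K_t(X,\Delta)+\sum a_t(E)E,$$
where $E$ runs over the exceptional prime divisors. We call $(X,\F,\Delta)$ \textit{$t$-lc} if $a_t(E)\ge0$ for all $f$ and $E$. We call $f$ a \textit{$t$-log canonical model} if
\begin{enumerate}
\item $(Y,\F,\Delta_Y)$ is $t$-lc, and
\item $K_t(Y,\Delta_Y)$ is ample over $X$.
\end{enumerate}
\end{Def}

We begin with uniqueness. Put
\begin{equation}\label{e-am}
\fa_m=\{g\in\OO_X : \ord_E g\ge -m\,a_t(E)\text{ for all exceptional $E$ over }X\}.
\end{equation}

\begin{lemma}\label{l-uni}
Suppose that some $f\colon Y\to X$ satisfies {\rm(1)}. Then the $f$-exceptional divisors suffice in \eqref{e-am}. A $t$-log canonical model exists if and only if $\bigoplus\fa_m$ is finitely generated, and it is then $\Proj_X\bigoplus\fa_m$.
\end{lemma}

\begin{proof}
Let $\Sigma=\sum a_t(E)E$ on $Y$. By (1), $a_t(G)\ge\ord_G\Sigma$ for all $G$, so $\fa_m=f_*\OO_Y(\lfloor m\Sigma\rfloor)$. If $\Sigma$ is ample, this gives $Y=\Proj\bigoplus\fa_m$. Conversely, suppose the algebra is finitely generated. Its Proj is the ample model of the big divisor $\Sigma$, so the map to it from $Y$ is a $\Sigma$-nonpositive birational contraction. Such a map preserves (1).
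\end{proof}

For induction on the dimension we need a class of objects that is stable under adjunction. Until the end of Section \ref{s-thr}, a variety is a normal quasi-projective variety over a finitely generated extension $\kappa$ of $\C$, that is, the generic fibre of a morphism of complex varieties. Differential forms are always taken over $\C$. Results on ordinary pairs apply by spreading out, or by passing to $\bar\kappa$. We write $A_{Y,\Gamma}$ for log discrepancies, and we identify a prime divisor $E$ with the valuation $\ord_E$.

\begin{Def}
A \textit{twisted foliation} on $Y$ consists of variables $u_1,\dots,u_k$ and a nonzero form $\omega=g\,\omega_1\wedge\dots\wedge\omega_q$ with $d\omega_i\wedge\omega=0$ for all $i$. Here $g\in\kappa(Y)$, and each $\omega_i$ is the sum of a rational $1$-form and a $\kappa(Y)$-linear combination of the $d\log u_j$. A \textit{change of gauge} is a substitution $d\log u_j\mapsto d\log u_j+\sum_i c_{ji}\,d\log f_i$ with $c_{ji}\in\Q$ and $f_i\in\kappa(Y)^*$.
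\end{Def}

The \textit{components} of $\omega$ are its coefficients with respect to the monomials in the $d\log u_j$. For a prime divisor $E$ over $Y$, let $\ord_E\omega$ and $\lord_E\omega$ be the least orders of the components in $\Omega^\bullet$ and in $\Omega^\bullet(\log E)$. A change of gauge alters neither $\lord_E\omega$ nor the components of top degree in the $d\log u_j$. Its effect on $\ord_E\omega$ depends only on its residues along $E$. Call a gauge \textit{optimal} along $E$ if it maximizes $\ord_E\omega$. The top components show that any gauge is optimal along all but finitely many divisors on $Y$. Using optimal gauges, put
$$\iota(E)=\lord_E\omega-\ord_E\omega\in\{0,1\},\qquad N_Y=-\sum_{G\subset Y}\ord_G\omega\cdot G .$$
We call $E$ \textit{invariant} if $\iota(E)=1$, and write $B^\inv$ for the invariant part of a divisor $B$. A foliation $\F=\ker\omega$ is the case $k=0$. Then invariance has its usual meaning and $K_\F=K_Y+N_Y$.

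A \textit{triple} $(Y,\Delta,t)$ consists of a $\Q$-factorial klt variety with a twisted foliation, an $\mathbb R$-divisor $\Delta\ge0$ and a real number $0\le t<1$. We put
\begin{gather*}
K(\Delta,t)=K_Y+tN_Y+\Delta,\qquad \theta(E)=\lord_E\omega+E(N_Y),\\
a(E)=A_Y(E)-t\theta(E)-E(\Delta).
\end{gather*}
The triple is \textit{lc} if $a\ge0$, and $E$ is an \textit{lc place} if moreover $a(E)=0$. For $E\subset Y$ we have $a(E)=1-t\iota(E)-E(\Delta)$. Thus, for $\Q$-factorial klt $Y$, Definition \ref{d-model} concerns the triple $(Y,\Delta_Y-t\Delta_Y^\inv,t)$.

\begin{lemma}\label{l-ext}
If $Y$ is $\Q$-factorial, $B$ is reduced and $(Y,B)$ is lc, then $\theta(E)\ge E(B^\inv)$ for all $E$. In particular $\theta\ge0$ for every triple.
\end{lemma}

\begin{proof}
By $\Q$-factoriality, there is locally a gauge that is optimal along every divisor. The components of $\omega$ are then sections of $\Omega^{[\bullet]}_Y(\log B)$ twisted by $N_Y-B^\inv$. On the index one cover of this divisor they become reflexive logarithmic forms on an lc pair. Such forms have at most logarithmic poles on any log resolution \cite[Theorem 1.5]{GKKP}. Finally, a finite cover multiplies $\lord$ by the ramification index.
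\end{proof}

For a log smooth pair $(W,B)$ with rational coefficients in $[0,1]$, put
$$L_{W,B}=K_W+B+N_W-\lfloor B\rfloor^\inv .$$
For reduced $B$, the \textit{coefficient ideal} is the fractional ideal generated by the coefficients of $\omega$ in local frames of $\Omega_W^\bullet(\log B)$. Such frames can be built from forms $d\log f_i$.

\begin{lemma}[Campana--P\u aun]\label{l-cp}
If $W$ is projective over $Z$ and $K_W+B$ is pseudo-effective over $Z$, then so is $L_{W,B}$.
\end{lemma}

\begin{proof}
Let $V$ be a general fibre, of dimension $d$. Restrict a top component of $\omega$ to $V$ and take its leading term for the filtration by forms from the base. This gives a nonzero section of some $\Omega^j_V(\log\lfloor B\rfloor)(N_W-\lfloor B\rfloor^\inv)$. On an adapted cover, the wedge product with it is a nonzero map from $\bigwedge^{d-j}\Omega^1(V,B)$ to the pullback of $L_{W,B}$. When $K_V+B$ is pseudo-effective, every quotient of a tensor power of the orbifold cotangent bundle has nonnegative degree on all movable classes of $V$ \cite[Theorem 1.3]{CP}. The lemma follows.
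\end{proof}

\section{Base loci}

We write $\mathbf B$ for the stable base locus.

\begin{theorem}\label{t-base}
Let $(W,B)$ be as above and projective over an affine variety $Z$. Let $F$ be a component of $\lfloor B\rfloor$ with $F\not\subset\mathbf B(K_W+B)$. Then $F\not\subset\mathbf B(L_{W,B}+H)$ for every ample $\Q$-divisor $H$.
\end{theorem}

We will apply Lemma \ref{l-cp} to a ring of restricted sections. This ring need not be Noetherian, so we need a substitute for the theorems of Seidenberg and Kaledin \cite{Sei,Kal} that derivations and Poisson brackets extend to the normalization. We obtain it from Wronskians along the leaves (cf.\ \cite{Per}) and the usual construction of points in a Berkovich spectrum.

\begin{proof}
\textit{Step 1: the restricted ring.} Write $L=L_{W,B}$. Localize $Z$ at the generic point of the image of $F$, and let $\kappa$ now denote the residue field. Write $K_W=\dv\eta_W$. Choose prime divisors $G_1=F,G_2,\dots,G_p$, not all in $\lfloor B\rfloor$. We include the components of $B$, $K_W$, $N_W$ and $H$, and the divisors along which the gauge is not optimal. Let $\Lambda=\bigoplus\mathbb ZG_i$ and
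$$\X=\Big(\Spec_W\bigoplus_{x\in\Lambda}\OO_W(x)z^x\Big)\times\mathbb A^{k+1}_{u_0,\dots,u_k},\qquad u=u_0\cdots u_k .$$
The function $z_i=z^{G_i}$ cuts out the preimage of $G_i$. Add rational multiples of the $d\log z_i$ to the $d\log u_j$ to make the gauge optimal along every $G_i$, and put
$$\eta'=z^{-K_W}\eta_W\wedge\bigwedge_i d\log z_i\wedge\bigwedge_j du_j,\qquad
\omega'=d\big(u\,z^{N_W-\lfloor B\rfloor^\inv}\omega\big)\wedge\bigwedge_{G_i\subset\lfloor B\rfloor}dz_i .$$
The top form $\eta'$ has no zeros or poles. The form in parentheses has only logarithmic poles, along $\lfloor B\rfloor$. Hence $\omega'$ is regular and closed, and it is decomposable by integrability. Its $du_0$-part does not vanish along $\X_0=\{z_1=0\}$.

Dividing by $dz_1$, we get forms $\eta_0$ and $\omega_0\ne0$ on $\X_0$. They define two brackets
$$\{f_1,\dots,f_r\}=\omega_0\wedge df_1\wedge\dots\wedge df_r/\eta_0
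\quad\text{and}\quad df_1\wedge\dots\wedge df_r/\eta_0,$$
each with the appropriate $r\ge1$. Statements about ``the brackets'' apply to both. Put $\gamma=u\,z^{\{B\}}$, a rational power of a function. Then $\gamma\omega_0/\eta_0$ has $\Lambda$-weight $L$.

Let $S$ be the image of $\OO(\X)$ in $\OO(\X_0)$. Its weights are the $x\in\Lambda$ that have a section not vanishing along $F$. They span a cone containing the ample divisors in $\Lambda$. So it suffices to show that $L$ lies in the closure of this cone.

Let $h_0\in S$ be the product of $u z_2\cdots z_p$ and a section of a multiple of $H$ not vanishing along $F$. Then $R=S[h_0^{-1}]$ is the ring of an affine open subset of $\X_0$. For $f\in R$ put
$$\mu_0(f)=\sup\{b/a : a\ge1,\ b\in\mathbb Z,\ f^a\in h_0^bS\}\le\ord_{u_0}f .$$
This is a \textit{pseudo-valuation}, by which we mean a function $\mu\colon R\to\mathbb R\cup\{\infty\}$ with $\mu(1)=0$, $\mu(f+g)\ge\min(\mu(f),\mu(g))$, $\mu(fg)\ge\mu(f)+\mu(g)$ and $\mu(f^a)=a\mu(f)$. Call a pseudo-valuation $\mu\ge\mu_0$ \textit{stable} if the brackets satisfy
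\begin{equation}\label{e-stable}
\mu(\{f_1,\dots,f_r\})\ge(r+1)\sum_i\min(0,\mu(f_i)).
\end{equation}
Note that $\mu\ge\mu_0$ implies $\mu(h_0^bf)=b+\mu(f)$.

\smallskip
\textit{Step 2: $\mu_0$ is stable.} Consider the foliation on $\X$ defined by $\omega'$, or by $dz_1$ for the second bracket. Let $x_1,\dots,x_r$ be rational functions that are coordinates on the general leaf. For $j\ge1$ put $l=\binom{r+j}{r}$ and $e=lj/(r+1)$. Using derivatives along the leaves, define
$$\Wr(g_1,\dots,g_l)=\{x_1,\dots,x_r\}^e\det\big(\partial_x^\alpha g_i/\alpha!\big)_{|\alpha|\le j,\ i\le l}.$$
By the chain rule this does not depend on $x$. At a point of codimension one the foliation is a subbundle, so $x$ can be chosen to make every factor regular. Hence $\Wr$ preserves $\OO(\X)$. It commutes with restriction to $\X_0$, so the corresponding operator on $\X_0$ preserves $S$.

Suppose that $\mu_0(f_i)>-\epsilon$ for all $i$, where $\epsilon>0$, and that $\{f_1,\dots,f_r\}\neq0$. Then $h_0^bf^\alpha\in S$ for all $|\alpha|\le j$, with $b=\epsilon j+O(1)$. Taking $x=f$, we find
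$$\Wr\big((h_0^bf^\alpha)_{|\alpha|\le j}\big)=\pm h_0^{bl}\{f_1,\dots,f_r\}^e\in S .$$
Letting $j\to\infty$ gives $\mu_0(\{f_1,\dots,f_r\})\ge-(r+1)\epsilon$, which implies \eqref{e-stable}.

\smallskip
\textit{Step 3: stable valuations.} Let $\mu$ be stable and $\mu(y)<\infty$. The increasing limit $\mu_y(f)=\lim_j(\mu(y^jf)-j\mu(y))$ is a pseudo-valuation with $\mu_y(yf)=\mu(y)+\mu_y(f)$. It is stable. Indeed, take $y'=y^jh_0^{-b}$ with $j$ large and $\mu(y')$ close to $0$, and use
\begin{equation}\label{e-leib}
y'^r\{f_1,\dots,f_r\}=\{y'f_1,\dots,y'f_r\}-\sum_if_i\{y'f_1,\dots,y',\dots,y'f_r\},
\end{equation}
where $y'$ stands in the $i$-th slot.

Given $0\ne g\in R$, Zorn's lemma gives a maximal stable $\nu$ such that $\nu(gf)=\mu_0(g)+\nu(f)$ for all $f$. Maximality gives $\nu_y=\nu$ whenever $\nu(y)<\infty$, so $\nu$ is multiplicative. Let $\mathcal V$ be the compact set of all multiplicative stable pseudo-valuations. We have shown
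\begin{equation}\label{e-min}
\mu_0=\min_{\nu\in\mathcal V}\nu .
\end{equation}

Let $\nu\in\mathcal V$. If $\nu(f)=\infty$, then applying \eqref{e-stable} to $h_0^{-b}f$ for $b\to\infty$ gives $\nu(\{f,f_2,\dots,f_r\})=\infty$. Using the second bracket, we see that all derivations of $R$ preserve the ideal $\{\nu=\infty\}$. So this ideal is zero and $\nu$ is a valuation, trivial on $\kappa$. By compactness, $\nu(f)$ is bounded on $\mathcal V$ for each $f\neq0$. The same is then true of $\nu(M)$ for each Cartier divisor $M$ on a projective model over $\kappa$. Applying \eqref{e-leib} with $y$ a common denominator shows that the brackets preserve the valuation ring of $\nu$.

The quotient $\{f_1,\dots,f_r\}/f_1\cdots f_r$ is alternating, and it turns products in each variable into sums. If $\nu$ is not discrete, the multiplicative group of the field is generated by elements of arbitrarily small nonnegative value. In that case
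\begin{equation}\label{e-log}
\nu(\{f_1,\dots,f_r\}/f_1\cdots f_r)\ge0\quad\text{for all nonzero rational functions }f_i .
\end{equation}
If $\nu$ is discrete with uniformizer $x$, the same holds with the bound $-\nu(x)\ge-1$. In both cases the second bracket gives
\begin{equation}\label{e-A}
\nu(K_V+D)\le1
\end{equation}
for every log smooth projective model $(V,D)$ of $\X_0$ over $\kappa$, where $K_V=\dv\eta_0$.

Call $\nu$ \textit{transverse} if \eqref{e-log} fails for the first bracket. Then $\nu$ is discrete. It is a multiple of some $\ord_G$, because blowing up a centre of codimension at least two raises $\nu(K_V)$ by at least $\nu(x)$. There are units $f_i$ such that the vector field $\partial=\{\,\cdot\,,f_2,\dots,f_r\}$ is regular along $G$ and $\partial x$ is a unit. This field is tangent to $\ker\omega_0$, so $G$ is not invariant. As $\omega_0$ is closed, its Lie derivative along $\partial$ vanishes. Also $\partial z_i=0$ for $F\ne G_i\subset\lfloor B\rfloor$. It follows that
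\begin{equation}\label{e-trans}
\ord_G\omega_0=0,\qquad \ord_Gz_i=0\quad(F\neq G_i\subset\lfloor B\rfloor),\qquad \ord_G\eta_0=0 .
\end{equation}
For the last equality, the unit $\partial x$ gives $\ord_G\eta_0\ge0$, and the second bracket gives the opposite inequality.

\smallskip
\textit{Step 4: conclusion.} Let $w_i^\pm$ be the valuation that assigns to $f\in R$ the least value of $\pm x_i$ on the weights $x$ of $f$. Choose a log smooth compactification $(V_0,D_0)$ of $\Spec R$ over $\kappa$ on which these valuations are divisors. We equip its models with the foliation $\omega_0$, and put $L_0=L_{V_0,D_0}-\dv\gamma$. Then $L_0\le0$ on $\Spec R$, and $w_i^\pm(L_0)=\mp G_i(L)$.

Fix $j\ge1$ with $jL_0$ integral, and a finite set $\mathcal V'\subset\mathcal V$. Consider the log resolutions $\pi\colon V\to V_0$, with $D$ the union of $\pi^{-1}D_0$ and the exceptional locus. The numbers $\nu(K_V+D)$ increase with $V$ and are bounded by \eqref{e-A}. Choose $V_1$ on which they are within $1/j$ of their suprema for all $\nu\in\mathcal V'$. Then choose $V\to V_1$ on which the coefficient ideal $\mathfrak c$ of $(V_1,D_1)$ is invertible and the transverse members of $\mathcal V'$ are divisors. For the other members, \eqref{e-log} gives $\nu(\mathfrak c)\ge\nu(K_{V_1}+D_1)$, and hence $\nu(L_{V,D})\le1/j$.

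Define $B_V\le D$ by giving each of these transverse divisors $G$ the coefficient $\min(1,\ord_G\gamma)$. By assumption there is $h_1\in S$, nonzero, coming from a section of some $m(K_W+B)$. The form
$$h_1\,\eta_0^{\otimes m}/(u\,z^{B-F})^m$$
is the product of a logarithmic pluricanonical form on $F$ and a power of the invariant volume form of a torus. It therefore has at most logarithmic poles on $V$, and none off $D$. By \eqref{e-trans} it is a section of $m(K_V+B_V)$. Lemma \ref{l-cp} now shows that $L_V=L_{V,B_V}-\dv\gamma$ is pseudo-effective. By construction $\pi_*L_V\le L_0$, and $\nu(L_V)\le1/j$ for all $\nu\in\mathcal V'$.

Fix a very ample $H_0$ on $V_0$ and put $H_1=K_{V_0}+(\dim V_0+2)H_0$. There is a rational power $g$ of a function with $\dv g+jL_V+\pi^*H_0\ge0$. Then $\Gamma=\dv g+jL_0+H_0$ is effective on $V_0$, and $\nu(g)\ge-1-\nu(H_0)$ on $\mathcal V'$. By Nadel vanishing, $\mathcal J(\Gamma)\otimes\OO(jL_0+H_1)$ is globally generated. Computing the multiplier ideal on a log resolution and using \eqref{e-A}, we get $\nu(\mathcal J(\Gamma))\ge\nu(\Gamma)-1+\nu(K_{V_0})$. So there is a nonzero
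$$h\in H^0(V_0,jL_0+H_1)\quad\text{with}\quad\nu(h)\ge-C\ \text{ for all }\nu\in\mathcal V',$$
where the integer $C$ depends on neither $j$ nor $\mathcal V'$.

These are linear conditions on a finite-dimensional $\kappa$-vector space. Hence one $h\ne0$ satisfies them for all $\nu\in\mathcal V$. After multiplying by a fixed element and enlarging $C$, we have $h\in R$. By \eqref{e-min}, a power of $hh_0^{C+1}$ lies in $S$. The valuations $w_i^\pm$ show that all weights of $hh_0^{C+1}$ are at bounded distance from $jL$. Letting $j\to\infty$ completes the proof.
\end{proof}

Next we use this to approximate lc triples by ordinary pairs.

\begin{lemma}\label{l-unif}
Let $Y$ be $\Q$-factorial, klt and projective over an affine $Z$, with a twisted foliation. Let $P$ be a semiample and $H$ an ample $\Q$-divisor, $E$ a prime divisor over $Y$, and $\beta\ge0$, $\epsilon>0$ rational. Call a $\Q$-divisor $\Gamma\ge0$, defined over an open subset of $Z$ meeting the image of $E$, \emph{admissible} if $(Y,\Gamma)$ is lc, $K_Y+\Gamma\sim_\Q P$ and $A_{Y,\Gamma}(E)\le\beta$.

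If an admissible divisor exists, there is $0\le\Gamma^*\sim_\Q N_Y+P+H$ such that
$$E(\Gamma^*)\ge\theta(E)-\beta\qquad\text{and}\qquad F(\Gamma^*)\le\theta(F)+\epsilon A_Y(F)$$
for every lc place $F$ of every admissible divisor.
\end{lemma}

\begin{proof}
Fix a resolution $\pi_0\colon W_0\to Y$ containing $E$, and put
$$M=\pi_0^*(N_Y+P+H)-\max(0,\theta(E)-\beta)E.$$
The members of $|M|_\Q$ correspond to the divisors $\Gamma^*$ satisfying the first inequality.

Let $\Gamma$ be admissible, and take a log resolution $\pi\colon W\to Y$ dominating $W_0$. Define $B$ from $\pi_*^{-1}\Gamma$ by giving $E$ and all exceptional divisors coefficient one. Then
$$K_W+B\sim_\Q\pi^*P+\sum A_{Y,\Gamma}(G)G,\quad
L_{W,B}\sim_\Q\pi^*(N_Y+P)+\sum\big(A_{Y,\Gamma}(G)-\theta(G)\big)G,$$
with sums over $G\subset\lfloor B\rfloor$. By Lemma \ref{l-cp}, $M$ is big. Given an lc place $F$, choose $W$ to contain it, and apply Theorem \ref{t-base} with $\pi^*H$ minus a small effective exceptional divisor. Pushing down to $Y$ shows that the infimum of $F(\Gamma^*)$ over $|M|_\Q$ is at most $\theta(F)$. (This infimum can be computed over any open subset of $Z$ meeting the image of $F$.)

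It remains to choose $\Gamma^*$ independently of $F$. As $M$ is big, there is a fixed $G_0\ge0$ such that the base ideal of $|mM|$ contains $\mathcal J(\|mM\|)(-G_0)$ for divisible $m$ \cite[11.2.21]{Laz}. By subadditivity, $\frac1mF(|mM|)$ exceeds its limit by at most $F(G_0)/m$. Since $Y$ is klt, $F(G_0)\le CA_Y(F)$ with $C$ independent of $F$. So the average of many general members of $\frac1m|mM|$ works for large $m$.
\end{proof}

\begin{Prop}\label{p-approx}
Let $(Y,\Delta,t)$ be an lc triple, projective over an affine $Z$, with $-K(\Delta,t)$ ample. For each prime divisor $E$ over $Y$ and each $\epsilon>0$ there is a klt $\Q$-pair $(Y,\Gamma)$ with $-(K_Y+\Gamma)$ ample and
$$A_{Y,\Gamma}(E)\le a(E)/(1-t)+\epsilon .$$
\end{Prop}

\begin{proof}
Decreasing $\Delta$ and $t$ slightly, we may assume that they are rational and that $a\ge\delta A_Y$ for a rational $\delta>0$. Put $H=-K(\Delta,t)$. Suppose we have a klt pair $(Y,\Gamma)$ and rational numbers $c\ge0$ and $\beta\ge a(E)/(1-t)$ with $K_Y+\Gamma\sim_\Q cH$ and $A_{Y,\Gamma}(E)\le\beta$. Such data exist for large $c$ and $\beta$.

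Apply Lemma \ref{l-unif} to $cH$, $\frac12H$, $\beta$ and $\delta$, and put $\Gamma'=\Delta+t\Gamma^*$. Then
$$K_Y+\Gamma'\sim_\Q(tc+\tfrac t2-1)H,\qquad A_{Y,\Gamma'}(E)\le a(E)+t\beta\le\beta .$$
We claim that $(Y,\Gamma')$ is klt. Otherwise a convex combination of $\Gamma$ and $\Gamma'$ is lc, with an lc place $F$ such that $F(\Gamma')\ge A_Y(F)$. Adding a general ample divisor makes this combination admissible. Hence
$$F(\Gamma')\le F(\Delta)+t\theta(F)+t\delta A_Y(F)<A_Y(F),$$
a contradiction.

After adding a general ample divisor to $\Gamma'$, we can repeat the construction with $(c,\beta)$ replaced by $(\max(0,tc-\frac12),\,a(E)+t\beta)$. Eventually $c=0$, so that $-(K_Y+\Gamma')$ is ample, and $\beta$ tends to $a(E)/(1-t)$.
\end{proof}

\begin{corollary}\label{c-extract}
Let $E$ be an lc place of an lc triple on $Y$. If $E\subset Y$, then $(Y,E)$ is lc. Otherwise there is a birational morphism $Y'\to Y$ from a $\Q$-factorial klt variety such that $E$ is the only exceptional divisor and $-E$ is ample over $Y$.
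\end{corollary}

\begin{proof}
Both statements are local on $Y$, since $Y'$ is unique. Apply Proposition \ref{p-approx} with $Z=Y$, and for the second statement \cite[Corollary 1.4.3]{BCHM}.
\end{proof}

\section{Log canonical thresholds}\label{s-thr}

In this section we verify the assumption of Lemma \ref{l-uni}. First we show that thresholds are computed by divisors.

Fix a triple and write $A=A_Y$. Let $(W,D)$ be a log smooth model of $Y$, with $D$ reduced and containing the exceptional locus, and let $\mathfrak c$ be its coefficient ideal. For a real valuation $v$ centred on $Y$, put
$$A_W(v)=v(K_{W/Y}+D),\quad \theta_W(v)=v(\mathfrak c)+v(N_Y),\quad a_W(v)=A_W(v)-t\theta_W(v)-v(\Delta).$$
These functions are continuous. The log discrepancy is $A=\sup_WA_W$, and the set $\{A\le1\}$ is compact (see \cite{JM}). In a frame $d\log f_i$, the coefficients of $\omega$ are those of the forms $\omega\wedge d\log f_J$ divided by $\bigwedge_i d\log f_i$. For divisorial $v$ the last form has logarithmic order $A(v)-A_W(v)$. Hence, on divisorial valuations,
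\begin{equation}\label{e-comp}
0\le\theta-\theta_W\le A-A_W,\qquad (1-t)(A-A_W)\le a-a_W\le A-A_W .
\end{equation}

\begin{Prop}\label{p-att}
Let $(Y,\Delta,t)$ be lc, and let $E_i$ be prime divisors with $a(E_i)/A(E_i)\to0$. Then there is an lc place whose centre contains the centres of infinitely many $E_i$. In particular, only finitely many centres of lc places are maximal.
\end{Prop}

\begin{proof}
We may assume that $Y$ is affine. Let $v$ be a limit point of the valuations $\ord_{E_i}/A(E_i)$, with centre $y$. The closure of $y$ contains infinitely many of the given centres. By \eqref{e-comp}, $a_W(v)\le-(1-t)(1-A_W(v))$ for every $W$.

Given $W$, choose a higher model $(W',D')$ on which $A_W$ and $a_W$ are given by divisors supported on $D'$. Retract $v$ to a monomial valuation on $(W',D')$, and decrease its weights slightly to rational ones. This gives a divisorial $v'\le v$ which satisfies, up to an arbitrarily small error,
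$$A_W(v)\le A(v')\le A(v),\qquad 0\le a(v')\le a_W(v)+A(v)-A_W(v).$$
Letting $A_W(v)$ tend to $A(v)$, we see that $A(v)=1$. We also see that there are divisorial $v'\le v$ with $A(v')\le1$ close to $1$ and $a(v')$ close to $0$.

Let $w$ be maximal among the valuations with $w\ge v$ on $\OO_{Y,y}$ and $A(w)\le1$. Let $\mathfrak b_m=\{g\in\OO_{Y,y}:w(g)\ge m\}$. On a klt variety, the lc threshold of a graded sequence of ideals is computed by a quasi-monomial valuation \cite[Theorem 1.1]{Xu}. We apply this at $y$, which becomes a closed point on a suitable geometric generic fibre. It gives a quasi-monomial $w'\ge w$ with $A(w')\le1$. So $w$ itself is quasi-monomial.

We claim that $a_W(w)\le0$ for every $W$. Fix a small rational $\delta>0$. By Proposition \ref{p-approx} there are $v'$ as above and a klt pair $(Y,\Gamma_1)$ with $A(v')\ge1-\delta^2$ and $A_{Y,\Gamma_1}(v')\le\delta^2$. Then $w(\Gamma_1)\ge1-2\delta^2$. Let $c_m$ be the lc threshold at $y$ of $\mathfrak b_m^{1/m}$ with respect to $(Y,(1-\delta)\Gamma_1)$. Let $w_m$ be a divisorial valuation computing it, with $A(w_m)=1$. Testing with $w$ gives $c_m\le\delta+2\delta^2$, while
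$$c_m\,w_m(\mathfrak b_m)/m=1-(1-\delta)w_m(\Gamma_1)\ge\delta .$$
So any limit point $w^\delta$ of the $w_m$ satisfies $w^\delta\ge w/(1+2\delta)$.

Near $y$, each $w_m$ is an lc place of an lc pair $(Y,\Gamma)$ with $\Gamma\ge(1-\delta)\Gamma_1$, and then $A_{Y,\Gamma}(v')\le2\delta$. Lemma \ref{l-unif} gives a single $\Gamma^*$ with $v'(\Gamma^*)\ge\theta(v')-2\delta$ and $w_m(\Gamma^*)\le\theta(w_m)+\delta$ for all $m$. Thus $a_W(w_m)\le a(w_m)\le1+\delta-w_m(\Delta+t\Gamma^*)$, and
$$a_W(w^\delta)\le1+\delta-\frac{v'(\Delta+t\Gamma^*)}{1+2\delta}\le1+\delta-\frac{A(v')-a(v')-2\delta}{1+2\delta}.$$
We may take $a(v')\le\delta$, so the right side tends to $0$ with $\delta$. By maximality, $w$ is the only limit point of the $w^\delta$. This proves the claim.

Now choose $W$ on which $w$ is monomial, so that $A_W(w)=A(w)$. Choose $(W',D')$ as before, also resolving the ideal of $\bar y$. By \eqref{e-comp},
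$$\sum_{G\subset D'}w(G)\,a(G)\le a_W(w)+A(w)-A_W(w)\le0 .$$
So every $G$ with $w(G)>0$ is an lc place, and one of them has centre $\bar y$.
\end{proof}

\begin{lemma}[Adjunction]\label{l-adj}
Let $E\subset Y$ be an lc place of an lc triple $(Y,\Delta',t')$ with $t'>0$, and let $\Delta_j$ be the other components of $\Delta'$. There is a $\Q$-factorial klt model $E'\to E$ with a twisted foliation that has the following property. For any triple with $\Delta=(1-t\iota(E))E+\sum d_j\Delta_j$, we have $K(\Delta,t)|_{E'}\sim_{\mathbb R}K(\Delta_{E'},t)$, where a prime divisor $G\subset E'$ has coefficient
$$1-t\iota(G)-\frac{1-tl-\sum k_jd_j}{m}$$
in $\Delta_{E'}$. Here $m\in\mathbb N\cup\{\infty\}$ and the integers $l\ge\iota(G)$, $k_j\ge0$ depend only on $G$. If $(Y,\Delta,t)$ is lc, so is $(E',\Delta_{E'},t)$.
\end{lemma}

\begin{proof}
The pair $(Y,E)$ is lc by Corollary \ref{c-extract}. Let $E'$ be a $\Q$-factorial dlt modification of the normalization of $E$ with its different. Scale $\omega$ so that $\lord_E\omega=0$. Then $N'=N_Y-\iota(E)E$ does not contain $E$. Let $x$ be a uniformizer along $E$. Restrict $\omega$ to $E$ as a logarithmic form, writing $d\log u_{k+1}$ for $d\log x$. Restriction commutes with $d$, so we obtain a twisted foliation $\omega_E$. Changing $x$ is a change of gauge.

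Let $G$ be a prime divisor over $E$, and write it as $E\cap G'$ on a log smooth model. Let $v$ be the monomial valuation with weights $(j,1)$ along $(E,G')$. For $j\gg0$ we have $\lord_v\omega=\lord_G\omega_E$. Hence, with $\Delta_{E'}$ defined by restriction, the log discrepancy of $G$ for $(E',\Delta_{E'},t)$ is
$$a(v)=A_{Y,E}(v)-t\theta'(v)-\sum d_jv(\Delta_j),\qquad \theta'(v)=\lord_G\omega_E+G(N'|_E).$$
This proves the last assertion. Note that $\theta'(v)=\theta(v)-\iota(E)v(E)\ge0$ by Lemma \ref{l-ext}.

Now let $G\subset E'$. If $A_{Y,E}(v)=0$, then $\theta'(v)=v(\Delta_j)=0$, since $(Y,\Delta',t')$ is lc. We then take $m=\infty$, $l=\iota(G)$ and $k_j=0$. Otherwise $(Y,E)$ is plt at the codimension two point under $G$. \'Etale locally there, it is the quotient of a smooth pair $(\tilde Y,\tilde E)$ by a cyclic group of some order $m$, acting freely in codimension one \cite[Section 3.3]{Kol}. So $A_{Y,E}(v)=1/m$, $\theta'(v)=l/m$ and $v(\Delta_j)=k_j/m$ with nonnegative integers $l$ and $k_j$.

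In a suitable gauge, $\omega$ times a local equation of $N'$ is a logarithmic form on $(\tilde Y,\tilde E)$. Its restriction to $\tilde E$ is regular, of logarithmic order $l$ along the preimage of $G$. If $l=0$, its leading logarithmic term therefore has no residue. This property descends along finite covers, so $\iota(G)=0$.
\end{proof}

Fix $0<\tau<1$ and a DCC set $I\subset[0,1]$ containing $1$ and $1-\tau$. For $0<\lambda<1$, a \textit{$\lambda$-configuration} is a pair of triples $(Y,\Delta,\tau)$ and $(Y,\Delta',\lambda\tau)$ with the same twisted foliation, on a geometrically integral projective variety of positive dimension, such that
\begin{itemize}
\item $\Delta$ has coefficients in $I$ and $K(\Delta,\tau)$ is big;
\item $\Delta'\ge\lambda\Delta$, the second triple is lc, and $K(\Delta',\lambda\tau)\equiv0$.
\end{itemize}
We write $a$ and $a'$ for the two log discrepancy functions.

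\begin{Prop}\label{p-acc}
There is $\lambda_0=\lambda_0(n,\tau,I)<1$ such that the following hold for $\lambda_0\le\lambda<1$ and $\dim Y\le n$.
\begin{enumerate}
\item[$(L_n)$] If $\Delta$ has coefficients in $I$ and $(Y,\lambda\Delta,\lambda\tau)$ is lc, then $(Y,\Delta,\tau)$ is lc.
\item[$(G_n)$] There is no $\lambda$-configuration on $Y$.
\end{enumerate}
\end{Prop}

\begin{proof}
The statement $(G_0)$ is empty. Assume $(G_{n-1})$ for all $I$. Throughout, $\lambda$ is sufficiently close to $1$ in terms of $n$, $\tau$ and $I$.

\smallskip
\textit{Step 1.} We first rule out the following situation in dimension at most $n$. The morphism $Y\to Z$ is projective, $\Delta$ has coefficients in $I$, and $\Delta'\ge\lambda\Delta$. The triple $(Y,\Delta',\lambda\tau)$ is lc with $K(\Delta',\lambda\tau)\equiv_Z0$, while $K(\Delta,\tau)$ is ample over $Z$. Finally, some $E\subset Y$ with $a(E)=a'(E)=0$ has general fibres of positive dimension over its image in $Z$.

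Apply Lemma \ref{l-adj}. The numbers $y=\tau l+\sum k_jd_j$ form a DCC set, and $\lambda y\le1$ by log canonicity. So $y\le1$. The coefficients $c=1-\tau\iota(G)-(1-y)/m$ of $\Delta_{E'}$ therefore lie in a fixed DCC subset of $[0,1]$. The corresponding coefficient of $\Delta'_{E'}$ is at least
$$1-\lambda\tau\iota(G)-(1-\lambda y)/m\ge\lambda c .$$
So the generic fibre of $E'$ over the Stein factorization is a $\lambda$-configuration. This contradicts $(G_{n-1})$.

Now we prove $(L_n)$. If it fails, increase $\lambda$ to the threshold, which is less than $1$. Proposition \ref{p-att} gives an lc place $E$ of $(Y,\lambda\Delta,\lambda\tau)$, and $a(E)<0$. If $E\subset Y$, then $\tau\iota(E)+E(\Delta)=1/\lambda$, which contradicts the DCC. Otherwise extract $E$ by Corollary \ref{c-extract}, and give it the coefficients $1-\tau\iota(E)$ and $1-\lambda\tau\iota(E)$ in the two triples. This is the situation just ruled out, over $Z=Y$.

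\smallskip
\textit{Step 2.} Consider a $\lambda$-configuration of dimension $n$. If $K_Y$ is pseudo-effective, then so is $K_Y+N_Y$, by Lemma \ref{l-cp} on a resolution. The relation
$$(1-\lambda\tau)K_Y+\lambda\tau(K_Y+N_Y)+\Delta'\equiv0$$
then gives $K_Y\equiv N_Y\equiv\Delta\equiv0$, which contradicts bigness. So a $K_Y$-MMP ends with a Mori fibre space \cite{BCHM}. This MMP is crepant for the second triple, so the generic fibre is again a $\lambda$-configuration. By $(G_{n-1})$ the base is a point.

It is thus enough to exclude \textit{Fano} configurations, those with $-K_Y$ ample and Picard number one. On these we define $\deg M$ by $M\equiv-\deg(M)K_Y$. Lemma \ref{l-unif} with $P=0$ shows that $\deg N_Y\ge0$.

We will use the following change of model. Let $E$ be a prime divisor over a Fano configuration with $a'(E)\le1-\lambda$. Assume that $A_{Y,\Gamma}(E)<1$ for a klt pair with $-(K_Y+\Gamma)$ ample. If $E$ is exceptional, extract it. The resulting variety is of Fano type. Give $E$ the coefficient $1-\tau\iota(E)$ in $\Delta$, and pull back the second triple crepantly. Bigness is preserved because $a(E)\ge0$ by $(L_n)$. Also $1-\lambda\tau\iota(E)-a'(E)\ge\lambda(1-\tau\iota(E))$, so this is a $\lambda$-configuration. A $(-E)$-MMP does not contract $E$ and ends with a Mori fibre space. Its base is again a point. We obtain a Fano configuration on which $E$ is a divisor, with $a(E)=0$ and with $a'(E)$ unchanged.

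\smallskip
\textit{Step 3. If $n\ge2$, there is $\alpha>0$ such that every nonzero effective integral divisor $M$ on a Fano configuration has $\deg M>\alpha$.}

Suppose that $\deg M\le\alpha$, with $\alpha$ small. Choose a general $\Q$-divisor $H\ge0$ of degree one with $E(H)\le\frac12A_Y(E)$ for all $E$. For $0\le c\le1$ consider the triple
$$\big(Y,\ (1-2\alpha)\Delta'+cM+(2\alpha-c\deg M)H,\ (1-2\alpha)\lambda\tau\big).$$
Its divisor is numerically trivial. For $c=0$ its log discrepancies are at least $\alpha A_Y$. For $c=1$ the components of $M$ have log discrepancy at most $0$. By Proposition \ref{p-att}, it is lc with an lc place $E$ for some $c$. We thus have a $(1-2\alpha)\lambda$-configuration with $a'(E)=0$. Proposition \ref{p-approx}, applied to this triple scaled by a factor slightly less than one, allows the change of model of Step 2. The result contradicts Step 1.

\smallskip
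\textit{Step 4.} Suppose there is a sequence of Fano configurations with $\lambda\to1$. Assume first that all of them are $\epsilon$-lc for a fixed $\epsilon>0$, as is the case when $n=1$. Then they are geometrically bounded \cite[Theorem 1.1]{Bir21}. So there are very ample divisors $H$ over $\bar\kappa$ for which the integers $d=-K_Y\cdot H^{n-1}$ are bounded. The numbers $(\tau N_Y+\Delta)\cdot H^{n-1}$ lie in a DCC set and in the intervals $(d,d/\lambda]$, which is absurd.

After passing to a subsequence, there are therefore divisors $E$ with $\epsilon=A_Y(E)\to0$. Multiply $\Delta'$ and $\lambda$ by $1-\epsilon$, and add $\epsilon H$ to $\Delta'$, with $H$ as in Step 3. Then $a'(E)\le\epsilon\le1-\lambda$. Make the change of model of Step 2, and call the new variety $Y$ again. By transporting a general anticanonical $\Q$-divisor from the old variety, we see that $(Y,(1-\epsilon)E)$ is klt and $-(K_Y+(1-\epsilon)E)$ is nef. By the local and global ACC \cite[Theorems 1.1 and 1.5]{HMX}, eventually $(Y,E)$ is lc and $e=\deg E\le1$. By boundedness of complements \cite[Theorem 1.7]{Bir19}, $|-m(K_Y+E)|\ne\emptyset$ for some $m=m(n)$.

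Write $\Delta=(1-\tau\iota(E))E+\Delta_0$, $N'=N_Y-\iota(E)E$ and $x=\deg(\tau N'+\Delta_0)$. The two numerical conditions on a configuration give
$$1-e<x,\qquad\lambda x\le1-e+\epsilon .$$

Suppose that $e<1$. Then $1-e>\alpha/m$ by Step 3. So $\lambda'=(1-e)/x$ is less than $1$ and tends to $1$. The triple
$$\big(Y,\ (1-\lambda'\tau\iota(E))E+\lambda'\Delta_0,\ \lambda'\tau\big)$$
has numerically trivial divisor and has $E$ as an lc place. It is lc, being a convex combination of $(Y,E,0)$ and $(Y,\Delta,\tau)$. This contradicts Step 1.

So $e=1$, $m(K_Y+E)\sim0$ and $0<x\le\epsilon/\lambda$. Lemma \ref{l-cp}, applied on a resolution of $(Y,E)$, gives $\deg N'\ge0$. By Step 3 it follows that $\Delta_0=0$. Thus $N'$ is ample and $\deg N'\to0$.

Let $\pi\colon\hat Y\to Y$ extract the finitely many divisors $F$ with $A_Y(F)<1/m$, so that $\hat Y$ is $\frac1m$-lc. Each such $F$ is an lc place of $(Y,E)$. As $(Y,\Delta,\tau)$ is lc, Lemma \ref{l-ext} gives $\theta(F)=\iota(E)F(E)$. This says that $F(N')=-\lord_F\omega$, which is an integer. Hence $\pi^*N'$ is an integral, nef and big divisor, and $\pi^*N'-K_{\hat Y}$ is pseudo-effective. On a $\frac1m$-lc variety, a multiple of such a divisor bounded in terms of $n$ and $m$ defines a birational map \cite[Theorem 1.1]{Bir23}. So a bounded multiple of $N'$ is linearly equivalent to an effective divisor. This contradicts Step 3.
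\end{proof}

\begin{corollary}\label{c-finite}
If $X$ is affine and $t<1$, then some $f\colon Y\to X$ satisfies condition {\rm(1)} of Definition \ref{d-model}.
\end{corollary}

\begin{proof}
We may assume $t>0$. For a $\Q$-factorial klt model $Y\to X$, let $\lambda(Y)$ be the largest $\lambda\le1$ for which $(Y,\lambda(\Delta_Y-t\Delta_Y^\inv),\lambda t)$ is lc. Start with a resolution. Then $\lambda(Y)>0$, since $\theta\le CA_Y$ by \eqref{e-comp}.

Suppose that $\lambda=\lambda(Y)<1$. By Proposition \ref{p-att} there are lc places, with finitely many maximal centres. They are exceptional over $Y$ because $\lambda<1$. Extract a place $E$ with maximal centre. On the new model, the log discrepancy of a divisor $G$ for the same $\lambda$ has increased by $(1-\lambda)G(E)$. As $E$ is the whole preimage of its centre, the number of maximal centres drops. After finitely many steps no lc place is left, and then $\lambda(Y)$ has increased by Proposition \ref{p-att}.

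If we never reach $\lambda(Y)=1$, we obtain a strictly increasing sequence of thresholds, with limit $\lambda_\infty$. This contradicts $(L_n)$ for $\tau=\lambda_\infty t$ and a finite set $I$.
\end{proof}

\section{Existence of log canonical models}\label{s-ex}

We return to complex varieties. We need one more approximation lemma, this time on a variety that need not be klt.

\begin{lemma}\label{l-env}
Let $L$ be an ample line bundle on a normal projective variety $\bar X$. Let $\mathcal S$ be a finite set of prime divisors over $\bar X$, with numbers $b_E\ge0$. For a divisorial valuation $v$, let $\psi_\infty(v)$ be the infimum of $v(g)/m$ over all $m$ and all $0\neq g\in H^0(mL)$ with $E(g)\ge mb_E$ for $E\in\mathcal S$. Assume that such sections exist.

Then for every $\epsilon>0$ there are a linear system $V\subset H^0(mL)$ and a rational $0<c\le(1+\epsilon)/m$ such that $\psi(v)=c\,v(V)$ satisfies
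$$\psi(E)\ge b_E\quad(E\in\mathcal S),\qquad\psi\le(1+\epsilon)\psi_\infty .$$
\end{lemma}

\begin{proof}
We work on the Berkovich space of $\bar X$ over the trivially valued field $\C$, as in \cite{BJ}. An $L$-psh function is a decreasing limit of functions
$$\varphi_1(v)=\tfrac1m\max_i\big(\lambda_i-v(g_i)\big),$$
where the $g_i\in H^0(mL)$ have no common zero. The envelope property says that the usc regularization $\varphi^*$ of the supremum $\varphi$ of a family of $L$-psh functions bounded above is $L$-psh. It holds on normal varieties by \cite[Theorem 7.1]{Wu} or \cite[Theorem 6.1]{FHX}. Moreover $\varphi^*=\varphi$ at divisorial points \cite[Theorem 5.6]{BJ}.

Apply this to the functions $-v(g)/m$ in the definition of $\psi_\infty$. For any $\delta>0$ we get a function $\varphi_1\ge-\psi_\infty$ as above, which is at most $\delta$ at the trivial valuation and at most $1-b_E/\delta$ at each $\delta^{-1}\ord_E$. In particular $\lambda_i\le m\delta$. Let $V$ be spanned by the $g_i$ with $\lambda_i\ge-m$. Then $E(V)/m\ge b_E-2\delta$.

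If $\psi_\infty(v)\le1$, any index attaining the maximum at $v$ has $\lambda_i\ge-m$. Hence $v(V)/m\le\psi_\infty(v)+\delta$. By homogeneity, $v(V)/m\le(1+\delta)\psi_\infty(v)$ for all $v$. Now take $\delta$ small and $c$ slightly larger than $1/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
By Lemma \ref{l-uni} the model is unique, so the question is local. We may assume that $X$ is affine of dimension $n$, that $t>0$, and that $K_X+\Delta\sim_\Q0\sim_\Q K_\F+\Delta^\nin$. Put $s=t/(1-t)$, $A=a_0=A_{X,\Delta}$ and $\ell=a_1$, so that $a_t=(1-t)(A+s\ell)$.

By Corollary \ref{c-finite} and Lemma \ref{l-uni}, the ideals $\fa_m$ are defined by a finite set $\mathcal S$ of exceptional divisors with $a_t<0$. We have to prove that $\bigoplus\fa_m$ is finitely generated. Let $J$ be the ideal of the union of the centres of $\mathcal S$, and $U$ the complement of this union. For a divisorial valuation $v$ centred on $X$, put
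$$\phi(v)=\frac1{1-t}\inf_m\frac{v(\fa_m)}{m}.$$
Then $\phi\ge-(A+s\ell)$ on exceptional divisors, and $\phi=0$ over $U$.

We also have $v(J)\le C\phi(v)$ for a constant $C$. It suffices to check this for the finitely many components $G$ of $J$ on a log resolution. The centre of $G$ lies in that of some $E\in\mathcal S$, so it is the centre of a divisorial valuation $\ge\ord_E$. By Izumi's theorem \cite{Rees}, $\ord_G$ is then at least a positive multiple of $\ord_E$. Hence $\phi(G)>0$.

\smallskip
\textit{Step 1: the boundary.} Choose a normal projective compactification $\bar X$ and an effective ample Cartier divisor $H$ with support $\bar X\setminus X$. We measure degrees of functions by their poles along $H$. Choose $k_1\ge0$ such that $K_\F+\Delta^\nin$ on $\bar X$ is $\Q$-linearly equivalent to a divisor that is supported on $H$ and is at most $k_1H$. Put $k=k_1+2n+3$.

Apply Lemma \ref{l-env} with $b_E=\max(0,-s\ell(E))$ and $L=dH$. We take $d$ so large that $t(d+k)\le d$, and that $J^b$ is generated in degree at most $d$ for an integer $b\ge\max b_E$. Then $\psi_\infty(v)\le b\,v(J)\le bC\phi(v)$. So for any small rational $\epsilon>0$ we obtain $\psi=c\,v(V)$, where $c$ times the degree of $V$ is at most $d+1$, such that
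\begin{equation}\label{e-psi}
\psi(E)\ge-s\ell(E)\quad(E\in\mathcal S),\qquad \psi\le\psi_\infty+(1-t)\epsilon\phi .
\end{equation}

Let $\pi\colon\bar W\to\bar X$ be a log resolution of $\Delta$, $H$, $J$ and $V$ that contains $\mathcal S$, and let $W=\pi^{-1}X$. Let $M$ be $c$ times the average of many general members of the free part of $V$. Let $B$ be the closure of $\Delta_W$, plus $M$. Below, $G$ runs over the exceptional divisors of $W\to X$. On $W$ we have
$$K_W+B\sim_\Q\sum(A-\psi)(G)\,G .$$

\smallskip
\textit{Step 2. We claim that}
\begin{equation}\label{e-key}
(A-\psi)(G)\ge-(1+\epsilon)\phi(G)\quad\textit{for all }G .
\end{equation}
By \cite[Theorem 1.1]{OX}, the pair $(X,\Delta+\pi_*M)$ has a log canonical model. It is enough to prove \eqref{e-key} for the exceptional divisors $F$ of that model. Indeed, \eqref{e-key} says that a suitable rational power of each element of each $\fa_m$ is a section of $K_W+B$, and this can be tested on the log canonical model.

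Fix such an $F$. Let $H'$ be an ample divisor on $\bar W$ equal to a multiple of $\pi^*H$ minus an effective exceptional divisor, and let $\delta>0$ be small and rational. By \cite{BCHM}, $K_{\bar W}+B+\delta H'$ has an ample model over $\bar X$. This model does not contract $F$, because $F\not\subset\mathbf B(K_W+B)$. By the bound on lengths of extremal rays, adding $(2n+1)H$ gives an ample divisor on it. Therefore
$$F\not\subset\mathbf B\big(K_{\bar W}+B+\delta H'+(2n+1)\pi^*H\big).$$

Add general members of $|\delta H'|_\Q$ and $|(2n+1)\pi^*H|_\Q$ to $B$, and raise the coefficients of the invariant components of $\Delta$ to one. Now apply Theorem \ref{t-base}. It shows that $F$ is not in the stable base locus of
$$K_\F+\Delta_W^\nin+M+(2n+1)\pi^*H+2\delta H' .$$
Apart from the term $2\delta H'$, this divisor is $\Q$-linearly equivalent on $W$ to $\sum(\ell-\psi)(G)G$. So there is a rational power $g$ of a regular function on $X$ with
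$$\deg g\le d+k,\qquad E(g)\ge(\psi-\ell)(E)\quad(E\in\mathcal S),\qquad F(g)\le(\psi-\ell)(F)+O(\delta).$$
Then $g^t$ has degree at most $d$. By \eqref{e-psi}, $E(g^t)\ge-t(s+1)\ell(E)=-s\ell(E)$, so $E(g^t)\ge b_E$. Thus $g^t$ competes in the definition of $\psi_\infty$. Letting $\delta\to0$ gives $\psi_\infty(F)\le t(\psi-\ell)(F)$. Together with \eqref{e-psi}, this yields
$$\psi(F)\le-s\ell(F)+\epsilon\phi(F)\le A(F)+(1+\epsilon)\phi(F),$$
which proves \eqref{e-key}.

\smallskip
\textit{Step 3: finite generation.} As in \cite{OX}, we now lower the coefficients over $X\setminus U$. Put $\rho=1+2\epsilon$, where $\epsilon$ was chosen so that $2\epsilon|(A+s\ell)(E)|<1$ for all $E\in\mathcal S$. For a small rational $\delta>0$ define
$$\beta_G=\begin{cases}(A-\psi)(G)&\text{if $\pi(G)$ meets $U$},\\
\min\{(A-\psi)(G)-\delta,\ \rho(A+s\ell)(G)\}&\text{if }G\in\mathcal S,\\
(A-\psi)(G)-\delta&\text{otherwise.}\end{cases}$$
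Since $\phi>0$ over $X\setminus U$, \eqref{e-key} gives $\beta_G\ge-\rho\phi(G)$ for all $G$. Also $\beta_E\le\rho(A+s\ell)(E)$ for $E\in\mathcal S$. These two inequalities show that, for divisible $m$,
$$\pi_*\OO_W\Big(m\sum\beta_GG\Big)=\fa_{\rho m/(1-t)} .$$

By \eqref{e-psi} we have $A-\psi\le A+s\ell$ on $\mathcal S$. So $0\le(A-\psi)(G)-\beta_G\le1$ for all $G$. Therefore $\sum\beta_GG\sim_\Q K_W+B'$ for a boundary $B'\le B$ whose coefficients over $X\setminus U$ are less than one. The preimage of $X\setminus U$ is part of a simple normal crossing divisor containing $B'$. Hence every stratum of $\lfloor B'\rfloor$ meets $\pi^{-1}U$.

Over $U$ the divisor $\sum\beta_GG$ is effective and exceptional. So $(W,B')$ has a good minimal model over $U$, namely a dlt modification of the lc pair $(U,\Delta+\pi_*M)$. By \cite[Theorem 1.1]{HX}, a dlt pair has a good minimal model over $X$ if it has one over an open subset that meets the image of every stratum. Thus a Veronese subalgebra of $\bigoplus\fa_m$ is finitely generated, and so is $\bigoplus\fa_m$.
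\end{proof}

\begin{proof}[Proof of Corollary \ref{c-vol}]
On the model, the exceptional divisor $\Sigma=\sum a_t(E)E$ is relatively ample. As in \cite[Lemma 2.4]{OX}, the negativity lemma shows that $-\Sigma$ is effective and that its support is the whole exceptional locus. The image of this support is therefore the locus in question. Since $\fa_m=f_*\OO_Y(\lfloor m\Sigma\rfloor)$, the limit equals $(-\Sigma)\cdot\Sigma^{n-1}$.
\end{proof}

We end with the example that proves Theorem \ref{t-sharp}. Its mechanism is a line bundle that is trivial on a curve but not torsion on the first infinitesimal neighbourhood. This goes back to Grauert and to Keel \cite{Keel}, and it was used for projective foliations in \cite{ACSS}. Here we also have to make the foliated log canonical divisor exceptional.

\begin{Ex}[Non-existence for $t=1$]
Let $C$ and $C'$ be smooth projective curves of genus at least two, and $S=C\times C'$. We omit pullbacks from the notation. A nonzero class in $H^1(K_C)\otimes H^0(K_{C'})\subset H^1(S,K_S)$ defines an extension
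$$0\to\OO(K_S)\to\mathcal E\to\OO_S\to0 .$$
It splits on each $\{p\}\times C'$, but not on a general $C\times\{p'\}$. Let $V=\mathbb P(\mathcal E)$, with tautological class $\xi$, and let $E$ be the section given by $\mathcal E\to\OO_S$. Then $\xi|_E\sim0$, $E\sim\xi-K_S$ and $K_V\sim-2E$.

Fix a reduced canonical divisor $\sum p_i$ on $C$. The fibre of $V\to C$ over $p_i$ is $\mathbb P(\OO\oplus\OO(K_{C'}))$. In it, blow up a smooth member of $|2\xi|$ disjoint from $E$. We obtain a semistable family $Y\to C$ with singular fibres $F_i+G_i$, where the $G_i$ are exceptional. Put $F=\sum F_i$, and let $\F$ be the foliation by the fibres. Then
$$K_\F=K_{Y/C}\sim-2E-F,\qquad L:=K_\F+E\sim-E-F .$$
The foliation is a subbundle of $T_Y(-\log(E+F+\sum G_i))$. So $(Y,\F,E+F)$ is $1$-lc, by the first inequality in \eqref{e-comp}.

The divisor $-3E-2F$ restricts to $3K_S-2K_C$ on $E$ and to $\xi+3K_{C'}$ on $F_i$. Both are ample. By \cite[Corollary 6.10]{Art}, $E\cup F$ contracts to a normal point of an algebraic space. Let $X$ be an affine \'etale neighbourhood with a single point above this one, and replace $Y$ by its base change to $X$. Then $K_\F\sim0$ on $X$, and $K_1(Y,\Delta_Y)=L$ for $\Delta=0$.

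We have $L|_E\sim K_{C'}$ and $L|_{F_i}\sim\xi+K_{C'}$, so $L$ is nef over $X$. If the $1$-log canonical model existed, $L$ would be semiample, by Lemma \ref{l-uni} and the negativity lemma. Let $\Gamma=C\times\{p'\}\subset E$ be general, and let $2\Gamma$ be its first neighbourhood in the ruled surface above it. As $L\cdot\Gamma=0$, the class $L|_{2\Gamma}=-\xi|_{2\Gamma}$ would be torsion. It lies in
$$\ker\big(\operatorname{Pic}2\Gamma\to\operatorname{Pic}\Gamma\big)=H^1(C,K_C),$$
which is torsion free, so it would be trivial. But the direct image of $\OO_{2\Gamma}(\xi)$ is $\mathcal E|_\Gamma$, and a trivialization would split the extension. Hence $(X,\F,0)$ has no $1$-log canonical model.

In this threefold $K_X$ is not $\Q$-Cartier. To meet all the assumptions of Theorem \ref{t-main}, let $T\to C$ be the total space of $\OO(-K_C)^{\oplus2}$, with fibre coordinates $y_1,y_2$. Let $\Delta_T=\{y_1y_2(y_1+y_2)=0\}$, so that $K_T+\Delta_T\sim0$. Put $Y'=Y\times_CT$, foliated by the fibres over $T$. Let $Y'\to X'$ be the Stein factorization of the projective morphism $Y'\to X\times\Spec H^0(T,\OO_T)$. It is birational, and its exceptional divisors are the preimages of $E$ and the $F_i$.

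The divisor $\Delta'$ induced by $\Delta_T$ on $X'$ is reduced and invariant, and $K_{X'}+\Delta'\sim K_\F\sim0$. As before, $Y'$ is $1$-lc, and $K_1(Y',\Delta'_{Y'})$ is the pullback of $L$. It is nef over $X'$. It is not semiample, because its restriction to the zero section $Y$ is not. So $(X',\F,\Delta')$ has no $1$-log canonical model either.
\end{Ex}

\end{document}
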